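# Locally biholomorphic Julia sets are algebraically related

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dujardin, Favre and Gauthier asked whether a holomorphic map that locally identifies the Julia sets of two non-integrable rational maps must come from an algebraic correspondence. When the Julia set is the sphere, a circle or an arc, the map is also assumed to preserve the measure of maximal entropy up to a bounded factor. We prove that the answer is yes. The main step is a rigidity theorem for local symmetries at the boundary of a Siegel disc or Herman ring, with no assumption on the rotation number or on the topology of the boundary.

## 1. Introduction

All rational maps have degree at least two. We write $J_f$ for the Julia set of $f$ and $\mu_f$ for its measure of maximal entropy. The set $J_f$ is *smooth* if it is $\mathbb P^1$, a circle or an arc of a circle. The map $f$ is *integrable* if it is conjugate to a power map, to $\pm$ a Chebyshev polynomial, or to a Lattès map. Integrable maps have smooth Julia sets.

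The following theorem solves the Problem posed in the introduction of [DFG].

**Theorem A.** *Let $f,g$ be rational maps, $U$ a connected open set meeting $J_f$, and $\sigma:U\to\mathbb P^1$ a nonconstant holomorphic map. Assume one of the following.*

*(i) $J_f$ is not smooth and $\sigma^{-1}(J_g)=J_f\cap U$.*

*(ii) $J_f$ is smooth, $f$ and $g$ are not integrable, and $C^{-1}\mu_f\le\sigma^*\mu_g\le C\mu_f$ on $U$ for some $C$.*

*Then the graph of $\sigma$ lies in an irreducible algebraic curve in $\mathbb P^1\times\mathbb P^1$ that is preperiodic under $(f^a,g^b)$ for some $a,b\ge1$. Moreover $\deg f^a=\deg g^b$, and $\sigma^*\mu_g=c\,\mu_f$ on $U$ for a constant $c>0$.*

### Previous results

Luo [Lu] treated polynomials of equal degree with connected, locally connected Julia sets. Dujardin, Favre and Gauthier [DFG] treated topological Collet–Eckmann polynomials. They also treated rational maps when the two measures are comparable (proportional, if $J_f$ is smooth) and $\sigma$ sends a repelling periodic point to a preperiodic point.

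The strongest previous results are due to Ji and Xie [JX]. They prove case (i) under any one of three additional hypotheses:

- $\sigma$ identifies the classes of two non-atomic ergodic invariant measures with positive Lyapunov exponents;
- the non-conical points of one of the maps form a set of Hausdorff dimension zero;
- both maps are polynomials, and one Julia set is disconnected or locally connected.

In case (ii) they assume that the measures are exactly proportional.

Theorem A removes all these hypotheses. It is new even for quadratic polynomials, whose Julia sets need not be locally connected.

### Consequences

**Corollary B.** *If $J_f=J_g$ is not smooth, then $\mu_f=\mu_g$, and $f$ and $g$ have the same preperiodic points.*

Levin and Przytycki [LP] characterized equality of the measures by a functional equation. They derived that equation from $J_f=J_g$ when there are no parabolic basins, Siegel discs or Herman rings. Dinh [Di] treated a class of maps with parabolic points. The general case is recorded as open in [Du].

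**Corollary C.** *Suppose $J_g$ is not smooth. A point $q\in J_g$ is eventually mapped to a repelling cycle if and only if there is a holomorphic germ $\varphi$ fixing $q$, with $0<|\varphi'(q)|<1$ and $\varphi^{-1}(J_g)=J_g$ near $q$.*

This was anticipated in [DFG, §3], and proved there for topological Collet–Eckmann maps.

**Corollary D.** *Suppose $J_f$ is not smooth, and let $\Lambda_\Gamma$ be the limit set of a non-elementary Kleinian group $\Gamma$. There is no biholomorphism $\sigma:U\to U'$ with $\sigma(\Lambda_\Gamma\cap U)=J_f\cap U'\neq\emptyset$.*

The quasiconformal analogue is false [LMM].

### Method

We start from the idea of Dinh's paper [Di]. In a coordinate where the dynamics is linear, a second symmetry can be rescaled and combined with the dynamics to produce a flow, and a non-smooth Julia set admits no flow. At a parabolic point, Dinh obtains the flow from two incommensurable translations in the Fatou coordinate.

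We carry this idea to the boundary of a rotation domain, where there is no fixed point at which to rescale. In the linearizing coordinate, a symmetry has an angular derivative $\lambda$ at many boundary points. For all but countably many $\lambda$, the closest returns of the rotation are incommensurable with their images under the symmetry, and together they generate all translations in the limit. A counting lemma shows that the resulting maps extend across the Julia set. This is done in §3.

Attracting and parabolic basins are treated in §4, and case (i) is completed in §5. Case (ii), in §6, uses Dinh's rescaling at repelling points. The corollaries are proved in §7.

We use freely Koebe's theorems, Sullivan's theorem, the classification of Fatou components, and the other basic facts in [Be, Mi]. The measure $\mu_f$ has support $J_f$ and continuous local potentials. It is the only non-atomic probability measure with $f^*\mu_f=(\deg f)\mu_f$.

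## 2. A criterion for algebraicity

A *symmetry from $f$ to $g$* is a nonconstant holomorphic map $\sigma$, on a connected open set $U$ meeting $J_f$, such that $\sigma^{-1}(J_g)=J_f\cap U$. In both cases of Theorem A, $\sigma$ is a symmetry. Convergence of maps is always locally uniform.

**Levin's theorem** ([Le]; see [DFG, Theorem 2.1]). *If $J_f$ is not smooth, and symmetries $h_j$ from $f$ to $f$ converge to the identity on a fixed domain, then $h_j=\mathrm{id}$ for large $j$.*

The conclusion fails near every point of a smooth Julia set other than an endpoint. So in case (i), $J_g$ is not smooth either. Thus $f$ and $g$ are non-integrable throughout.

### Invariant curves

The irreducible germs of analytic curves in $\mathbb P^1\times\mathbb P^1$ that are neither horizontal nor vertical form a disconnected Riemann surface, with Puiseux parametrizations as charts. Let $X$ be a connected component, with coordinate projections $\pi_1,\pi_2$. It is compact exactly when it is the normalization of an algebraic curve.

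Suppose that $(f^a,g^b)$, with $a,b\geq1$, sends one germ of $X$ to a germ of $X$. By analytic continuation it induces a holomorphic map $G:X\to X$ with finite fibres, satisfying $\pi_1G=f^a\pi_1$ and $\pi_2G=g^b\pi_2$. The following argument is due to Inou and Ji–Xie; see [JX, §2].

**Lemma 2.1.** *If $X$ is not hyperbolic and $G$ is not an automorphism, then $X$ is compact. If $X$ is compact, then $X\cong\mathbb P^1$, $\deg G=\deg f^a=\deg g^b$, and both $\pi_1^*\mu_f$ and $\pi_2^*\mu_g$ are multiples of $\mu_G$.*

*Proof.* Suppose $X$ is $\mathbb C$ or $\mathbb C^*$ and $G$ is not an automorphism. Then $G$ is rational of degree at least two. Eremenko's theorem [Er, Theorem 2] says that if a transcendental meromorphic function on $\mathbb C$ or $\mathbb C^*$ semiconjugates such a $G$ to a rational map, that map is Lattès. So $\pi_1,\pi_2$ are rational and the curve is algebraic, contradicting the noncompactness of $X$.

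If $X$ is compact, the equality of degrees is immediate, and $X$ is a sphere or a torus. A torus would make $f$ a Lattès map. Both pulled-back measures are non-atomic and satisfy $G^*\nu=(\deg G)\nu$. ∎

Call a symmetry *dynamical* if its graph lies in an irreducible algebraic curve preperiodic under some $(f^a,g^b)$, $a,b\ge1$. The maps $(f^n,g^m)$ are finite and commute. Hence being dynamical is unaffected by:

- restricting $\sigma$, or taking a local inverse;
- postcomposing with $g^m$, or precomposing with an inverse branch of $f^n$;
- replacing $f$ and $g$ by iterates.

If $\sigma$ is dynamical, the last sentence of Theorem A follows from Lemma 2.1, applied to a periodic image of the curve. So we need only prove that $\sigma$ is dynamical.

### Horseshoes

A *horseshoe* for $f$ is a round disc $D$ with two univalent inverse branches $\varphi_0,\varphi_1:D\to D$ of iterates of $f$, whose images have disjoint closures in $D$. For a binary word $w$ put $\varphi_w=\varphi_{w_1}\circ\dots\circ\varphi_{w_k}$. The sets $\varphi_w(D)$ shrink exponentially. An infinite word $\omega$, with prefixes $\omega|k$, codes the point $\bigcap_k\varphi_{\omega|k}(D)$ of $J_f$. Distinct words code distinct points.

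There is a horseshoe in any neighbourhood of a repelling periodic point $p$ that is not postcritical. Take for $\varphi_0$ a high iterate of the local inverse at $p$. For $\varphi_1$, compose $\varphi_0$ with an inverse branch sending $p$ to another point of $D$.

Given any horseshoe, *we may assume that $\sigma$ is defined and injective on $D$*. Indeed, some coded point is not postcritical, and it has an iterated preimage in $U$. Precompose $\sigma$ with the corresponding inverse branch and with a suitable $\varphi_w$.

**Lemma 2.2.** *Let $\sigma:D\to\mathbb P^1$ satisfy (i) or (ii). Let $\omega$ be an infinite word that is not eventually periodic, and put $\psi_k=\sigma\varphi_{\omega|k}$. Each of the following conditions implies that $\sigma$ is dynamical.*

*(a) Some sequence $g^{m_j}\psi_{k_j}$, with $k_j\to\infty$, converges to a nonconstant map on a subdomain of $D$ meeting $J_f$.*

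*(b) There are $\delta,C>0$ such that for every large $k$, some $m\le Ck$ satisfies $\operatorname{diam}g^m\psi_k(D)>\delta$ in the spherical metric.*

*(c) There is $C$ such that $\mu_g(\psi_k(D))\ge e^{-Ck}$ for large $k$.*

*Proof.* (c)⇒(b). No critical point in $J_g$ is periodic. So the local degrees of all iterates of $g$ at points of $J_g$ are bounded by some $M$. Choose $N$ with $\deg g^N\ge2M$. Choose $\delta$ such that $g^N$ is at most $M$-to-one on any open set $S$ of diameter at most $\delta$ that meets $J_g$. Then $\mu_g(g^NS)\ge2\mu_g(S)$ for such sets. As $\mu_g$ has mass one, (b) follows.

(b)⇒(a). We may take $\delta$ small. Let $t_k$ be the least $m$ with $\operatorname{diam}g^m\psi_k(D)>\delta$. The sequence $t_k$ is nondecreasing, tends to infinity, and is eventually at most $Ck$. So $t_{k+1}-t_k\le2C$ for infinitely many $k$.

The maps $g^{t_k-1}\psi_k$ have images of diameter at most $\delta$, so they form a normal family. Since $g$ is Lipschitz, for these $k$ the image of $\varphi_0(D)\cup\varphi_1(D)$ has diameter bounded below. Their limits are therefore nonconstant.

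Now assume (a), and write $\Psi_j=g^{m_j}\psi_{k_j}$. Near a point of $J_f$ where the limit is not critical, the symmetries $\Psi_{j+1}^{-1}\Psi_j$ converge to the identity. In case (i) they are eventually the identity by Levin's theorem.

In case (ii) we have $C^{-1}c_j\mu_f\le\Psi_j^*\mu_g\le Cc_j\mu_f$ for constants $c_j$. Convergence to a nonconstant map keeps $c_j$ away from $0$ and $\infty$. The same conclusion then follows from Proposition 6.1, whose proof does not use this lemma.

Thus, after discarding finitely many terms, all the $\Psi_j$ equal one map $\Psi$ on $D$. Since $\operatorname{diam}\psi_k(D)\to0$, we have $m_j\to\infty$. Take $m_j$ and $k_j$ strictly increasing. Then
$$\Psi=g^{m_{j+1}-m_j}\circ\Psi\circ\varphi_{u_j},\tag{1}$$
where $u_j$ is the block of $\omega$ from position $k_j+1$ to position $k_{j+1}$.

Let $X$ contain the graph of $\Psi$. Equation (1) gives commuting self-maps $G_j$ of $X$. Each has a repelling fixed point, lying over the fixed point of $\varphi_{u_j}$. In particular $X$ is not hyperbolic.

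Suppose $X$ is not compact. By Lemma 2.1 all the $G_j$ are automorphisms. As they have repelling fixed points, $X=\mathbb C$, and as they commute, they have the same fixed point. Hence the $\varphi_{u_j}$ have a common fixed point. It is coded both by $u_1u_2u_3\dots$ and by $u_1u_1u_1\dots$, contrary to the choice of $\omega$. So $X$ is compact and $\sigma$ is dynamical. ∎

## 3. Rotation domains

In this section $J=J_g$ is not smooth, $d=\deg g$, and $A$ is an invariant Siegel disc or Herman ring of $g$.

A *collar* is an invariant annular neighbourhood of an end of $A$, bounded inside $A$ by an invariant circle. It is parametrized by a holomorphic map
$$\chi:\{0<\operatorname{Im}\zeta<y_0\}\to A,\qquad \chi(\zeta+1)=\chi(\zeta),\qquad g\chi(\zeta)=\chi(\zeta+\alpha).$$
Here $\alpha$ is irrational, $\chi$ is injective modulo $1$, and $\chi(\zeta)$ approaches $J$ exactly when $\operatorname{Im}\zeta\to0$.

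Fix one collar for each end, with disjoint closures in $A$. Their complement in $A$ is compact and has nonempty interior, in which we put $\infty$. Then $\chi$ is bounded, and the forward orbit of $\infty$ stays away from $J$.

**Theorem 3.1.** *Let $h:V\to\mathbb P^1$ be an injective symmetry of $g$. Suppose that for some component $\Omega$ of $V\setminus J$, the sets $\Omega$ and $h(\Omega)$ lie in the same collar. Then the graph of $h$ lies in an irreducible algebraic curve invariant under $(g,g)$.*

### 3.1 Angular derivatives

Since $\partial A$ need not be locally connected, we cannot apply Schwarz reflection to $\chi^{-1}h\chi$. We use the following substitute.

**Lemma 3.2.** *There are a Jordan domain $\Sigma\subset\chi^{-1}(\Omega)$ with rectifiable boundary, a univalent map $\tilde h$ on $\Sigma$ with $h\chi=\chi\tilde h$, and a set $K\subset\partial\Sigma\cap\mathbb R$ of positive measure, such that for each $x\in K$:*

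- *$\Sigma$ contains truncated cones at $x$ of every aperture less than $\pi$;*
- *$\chi$ has a nontangential limit $\chi(x)\in V\cap J$;*
- *as $\zeta\to x$ nontangentially, $\tilde h$ has a real limit $\tilde h(x)$, and $\tilde h'$ has a limit $\lambda(x)\in(0,\infty)$.*

*Proof.* Choose $a\in\partial\Omega\cap V\subset J$ and $r$ with $\overline{B(a,r)}\subset V$. Let $\nu$ be the normalized restriction of $\mu_g$ to $B(a,r/4)$, and put $p(z)=-\int\log|z-w|\,d\nu(w)$. This function is bounded above and harmonic on $\mathbb C\setminus J$. It is at least $\log(2/r)$ on $B(a,r/4)$, and at most $\log(4/(3r))$ outside $B(a,r)$.

Define $u=\max(p-\log(3/(2r)),0)$ on $\Omega$, and $u=0$ on $A\setminus\Omega$. Then $u$ is bounded, continuous and subharmonic on $A$, and is not identically zero. The mean $\int_0^1u(\chi(x+iy))\,dx$ is convex in $y$ and tends to zero as $y\to y_0$. So it does not tend to zero as $y\to0$.

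By Fatou's theorem, there is therefore a set of $x$ of positive measure such that the nontangential limit $\chi(x)$ exists and lies in $V$, and $\chi(x+iy)\in\Omega$ for arbitrarily small $y$. By connectedness, $\chi$ maps sufficiently short cones at such an $x$ into $\Omega$.

Choose a small $\eta$ and a compact set $K$ of such points, of positive measure and diameter less than $\eta$, so that $\chi$ maps
$$\Sigma=\{x+iy:\operatorname{dist}(x,K)<y<\eta\}$$
injectively into $\Omega$. Lift $h\chi$ through the covering $\chi$ to obtain $\tilde h$. The first assertion holds at density points of $K$.

We apply McMillan's twist theorem [Po, Theorem 6.18], which transfers to $\Sigma$ because $\partial\Sigma$ is rectifiable. At almost every $x\in K$, the map $\tilde h$ has a finite angular limit, and either it has a finite nonzero angular derivative or $\arg(\tilde h(\zeta)-\tilde h(x))$ is unbounded. Here $\tilde h(x)$ is real, because $h(\chi(x))\in J$, and $\operatorname{Im}\tilde h>0$. So the second alternative is impossible. The derivative is positive because cones of every aperture are mapped into the upper half-plane $\mathbb H$. It remains to remove a null set from $K$. ∎

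### 3.2 Three lemmas

The first lemma finds a disc that extends far across $J$ and avoids a given finite set.

**Lemma 3.3.** *For each $R\ge1$ there is $\varepsilon>0$ with the following property. If $P\subset\mathbb C$ is finite and nonempty, and $0<y\le\varepsilon/\#P$, then for some real $x$,*
$$B\big(\chi(x+iy),\,Ry|\chi'(x+iy)|\big)\cap P=\emptyset.$$

*Proof.* For $0\le j<N=\lfloor1/y\rfloor$, put $z_j=\chi(jy+iy)$ and $\rho_j=y|\chi'(jy+iy)|$. By Koebe's theorems, the discs $B(z_j,\rho_j/8)$ are disjoint. Also, for $M\geq2$, $|j-k|\le M$, and $y$ small in terms of $M$,
$$M^{-C}\le\rho_k/\rho_j\le M^C,\qquad |z_k-z_j|\le M^C\rho_j,\tag{2}$$
with $C$ absolute. Comparing areas gives a packing bound: for any point $p$, any $s>0$ and any $T\ge1$, only $O(T^2)$ indices $k$ satisfy both $s\le\rho_k\le2s$ and $|z_k-p|\le T\rho_k$.

Suppose that for every $j$ there is $p_j\in P$ with $|p_j-z_j|<R\rho_j$. Fix $j<N-M$. By (2) and the packing bound, only $O(R^2\log M)$ indices $k\in(j,j+M]$ satisfy $|z_k-p_j|\le(R+1)\rho_k$. Choose $M=M(R)$ larger than this number. Then some such $k$ has $|p_k-p_j|>\rho_k$. By (2), the distance $\delta=|p_k-p_j|$ is comparable to $\rho_j$, with constants depending only on $R$.

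Choose increasing sets $P_n\subset P$, $n\in\mathbb Z$, each a maximal $2^{-n}$-separated subset. Say that the points of $P_n\setminus P_{n-1}$ are born at scale $2^{-n}$. Take $n$ with $2^{-n}\le\delta/4<2^{1-n}$. There are points of $P_n$ within $2^{-n}$ of $p_j$ and of $p_k$. They are distinct and less than $2^{4-n}$ apart, so one of them is not in $P_{n-4}$. Assign $j$ to that point.

The point assigned to $j$ is born at a scale comparable to $\rho_j$, and lies within $O_R(\rho_j)$ of $z_j$. By the packing bound, each point of $P$ receives $O_R(1)$ indices. Hence $N-M\le C(R)\#P$, which is false for small $\varepsilon$. ∎

The second lemma is the incommensurability statement.

**Lemma 3.4.** *There are an infinite set $Q$ of positive integers and a countable set $\mathcal E\subset\mathbb R$ with the following property. Let $\lambda\notin\mathcal E$ and $\eta>0$. Then there is $M$ such that for all large $q\in Q$ and all real $x,x'$, there are integers $j,j'\in[0,3q]$ and real numbers $s,s'$ with*
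$$s\equiv x-j\alpha,\quad s'\equiv x'-j'\alpha\pmod 1,\qquad |s|\le M/q,\qquad|s'-\lambda s|\le\eta/q.$$

*Proof.* For a continued fraction denominator $q$ of $\alpha$, consider the lattice
$$\mathcal L_q=\{(q(j\alpha+k),\,j/q):j,k\in\mathbb Z\}.$$
It has covolume one and no nonzero vector of length less than $1/2$. By Mahler's compactness theorem, $\mathcal L_q$ converges to a lattice $\mathcal L$ along some infinite set $Q$. Let $\mathcal E$ be the set of ratios of first coordinates of vectors in the dual lattice $\mathcal L^*$.

For $\lambda\notin\mathcal E$, consider the group
$$\{(a'-\lambda a,\,b,\,b'):(a,b),(a',b')\in\mathcal L\}\subset\mathbb R^3.$$
A character $(\xi,\tau,\tau')$ that is trivial on it has $(-\lambda\xi,\tau),(\xi,\tau')\in\mathcal L^*$, so $\xi=0$. Thus the closure of the group contains $\mathbb R\times\{(0,0)\}$. We can therefore choose finitely many pairs of vectors of $\mathcal L$, with $|b|,|b'|<1$, such that the numbers $a'-\lambda a$ are $\eta/2$-dense in $[-2-2|\lambda|,\,2+2|\lambda|]$.

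The points $j\alpha$, $q\le j<2q$, are $2/q$-dense modulo one. So we may first choose $j,j'\in[q,2q)$ with $|s|,|s'|\le2/q$. Take a pair above with $a'-\lambda a$ within $\eta/2$ of $q(s'-\lambda s)$, and replace it by a nearby pair in $\mathcal L_q$. Finally replace $(j,j',s,s')$ by $(j+qb,\,j'+qb',\,s-a/q,\,s'-a'/q)$. ∎

The third lemma is a commutator argument in the style of Ghys [Gh] and Loray–Rebelo [LR]. We say that $v$ *preserves* $E$ if $v(z)\in E\Leftrightarrow z\in E$ on the domain of $v$.

**Lemma 3.5.** *Let $|\theta|<1$ and $|1-\theta|\le1/100$. Let $v$ be holomorphic on the unit disc $\mathbb D$, with $\sup|v-\mathrm{id}|\le1/100$ and $v(0)\ne0$. If $v$ and $z\mapsto\theta z$ preserve a set $E$ on $\mathbb D$, then a sequence of non-identity holomorphic maps preserving $E$ converges to the identity on $\mathbb D$.*

*Proof.* Put $\epsilon=\sup|v-\mathrm{id}|$. Cauchy's estimate gives $|v'-1|\le4\epsilon$ on $B(0,3/4)$. So $v$ has a $2$-Lipschitz inverse on $B(0,2/3)$, and
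$$|\theta^{-1}v(\theta z)-v(z)|\le4|1-\theta|\epsilon\qquad(|z|<1/2).$$
Hence $w(z)=v^{-1}(\theta^{-1}v(\theta z))$ satisfies $|w-\mathrm{id}|\le8|1-\theta|\epsilon$ on $B(0,1/2)$. Also $w(0)\ne0$, since $\theta^{-1}v(0)\ne v(0)$.

Choose $n$ with $1/4\le|\theta|^n\le1/2$. The map $v_1(z)=\theta^{-n}w(\theta^nz)$ preserves $E$ on $\mathbb D$, moves $0$, and satisfies $\sup|v_1-\mathrm{id}|\le\epsilon/2$. Now iterate. ∎

### 3.3 The lift is affine

**Proposition 3.6.** *In Lemma 3.2, $\tilde h(\zeta)=\lambda\zeta+c$ with $\lambda>0$ and $c\in\mathbb R$.*

*Proof.* Suppose $\tilde h'$ is not constant. By Privalov's uniqueness theorem, $\lambda(x)$ takes each value only on a null set, so it takes uncountably many values. Choose two of them, $\lambda_1,\lambda_2\notin\mathcal E$, with $\theta=\lambda_1/\lambda_2\in(0.995,1)$.

*Step 1: choice of a disc.* Fix a large $R$, and take $\varepsilon$ from Lemma 3.3. Let $q\in Q$ be very large in terms of $R$, and put $y=\varepsilon/(6dq)$. The map $g^{3q}$ has at most $6dq$ critical values. So for some $x$, the disc
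$$B=B(z,R\rho),\qquad z=\chi(x+iy),\quad\rho=y|\chi'(x+iy)|,$$
contains none of them.

By Koebe's theorem $\rho\le4\operatorname{dist}(z,J)$, which tends to zero as $q\to\infty$. So $B$ also avoids the forward orbit of $\infty$. For $0\le j\le3q$, there is therefore a univalent branch $\Gamma_j:B\to\mathbb C$ of $g^{-j}$ with $\Gamma_j\chi(\zeta)=\chi(\zeta-j\alpha)$ near $x+iy$. By Koebe's theorem, this identity holds on $x+yS$ for any prescribed compact set $S\subset\mathbb H$, once $R$ is large.

*Step 2: construction of symmetries.* Let $(\lambda,t)$ be one of the pairs $(\lambda_1,0)$, $(\lambda_1,1)$, $(\lambda_2,0)$. Fix $x_0\in K$ with $\lambda(x_0)=\lambda$. Apply Lemma 3.4 to the numbers $x-x_0$ and $x+ty-\tilde h(x_0)$, with $\eta=\varepsilon/(6dR)$. We obtain $j,j',s,s'$ with $s=O_R(y)$ and $|s'-\lambda s|\le y/R$.

As $q\to\infty$, the point $x_0+s+iy$ tends to $x_0$ nontangentially. Hence $\Gamma_j(z)=\chi(x_0+s+iy)$ tends to $\chi(x_0)\in V$, and $\rho|\Gamma_j'(z)|=y|\chi'(x_0+s+iy)|$ tends to zero. For large $q$, the map $H=h\Gamma_j$ is thus defined, finite and univalent on $B(z,R\rho/2)$. For $|\zeta-i|<1/2$, the angular derivative at $x_0$ gives
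$$H\chi(x+y\zeta)=\chi\tilde h(x_0+s+y\zeta)=\Gamma_{j'}\chi\big(x+y(\lambda\zeta+t+e(\zeta))\big),\tag{3}$$
where $|e(\zeta)|\le2/R$ if $q$ is large. For each $R$, fix one sufficiently large $q$ that works for all three pairs.

*Step 3: rescaling.* Put $\iota(w)=z+y\chi'(x+iy)(w-i)$ and $J_R=\iota^{-1}(J)$. Let $R\to\infty$ along a suitable sequence. The maps $\zeta\mapsto\iota^{-1}\chi(x+y\zeta)$ converge to a univalent map $\chi_\infty$ on $\mathbb H$, with $\chi_\infty(i)=i$ and $\chi_\infty'(i)=1$.

Postcompose $\Gamma_{j'}\iota$ and $H\iota$ with the same affine map, to obtain $\hat\Gamma$ and $\hat H$ with $\hat\Gamma(i)=i$ and $\hat\Gamma'(i)=1$. Both are univalent on $B(i,R/2)$. Hence $\hat\Gamma\to\mathrm{id}$ on $\mathbb C$. By (3), $\hat H$ has a nonconstant limit near $i$. So it converges on $\mathbb C$ to a univalent entire map $U_{\lambda,t}$, which must be affine, and
$$U_{\lambda,t}\,\chi_\infty(\zeta)=\chi_\infty(\lambda\zeta+t).$$
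The maps $\hat\Gamma^{-1}\hat H$ preserve $J_R$ and converge to $U_{\lambda,t}$ on $\mathbb C$.

The form $(\chi_\infty''/\chi_\infty')\,d\zeta$ is thus invariant under the group generated by the three maps $\lambda\zeta+t$. This group contains $\zeta\mapsto\theta\zeta$ and all the translations $\zeta\mapsto\zeta+\theta^k$. The translations force $\chi_\infty''/\chi_\infty'$ to be constant, and the dilation forces it to vanish. So $\chi_\infty=\mathrm{id}$ and $U_{\lambda,t}(w)=\lambda w+t$.

*Step 4: contradiction.* Fix $k$ with $\theta^k<1/200$. By composition we obtain maps $u_R,v_R$ that preserve $J_R$ and converge on $\mathbb C$ to $\theta w$ and $w+\theta^k$.

The hyperbolic density of $A$ at $z$ is $(1+o(1))/\rho$, and it is at most $2/\operatorname{dist}(z,J)$. So $J_R$ meets $B(i,3)$. For large $R$, the map $u_R$ has a fixed point near $0$ attracting this disc, and this point therefore belongs to $J_R$. The normalized Koenigs coordinates of $u_R$ are univalent on discs exhausting $\mathbb C$, so they converge to the identity. For one large $R$, Lemma 3.5 thus applies to $u_R$ and $v_R$ in the Koenigs coordinate. Its conclusion contradicts Levin's theorem. ∎

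### 3.4 The slope is one

Put $\Lambda=\mathbb Z+\mathbb Z\alpha$. Let $\gamma(\zeta)=\lambda\zeta+c$, with $\lambda>0$ and $c$ real. Say that $\gamma$ is *realized* on a set $K\subset\mathbb R$ of positive measure if, for each $x\in K$, the vertical limit $\chi(x)$ exists and some invertible germ of symmetry $h_x$ at $\chi(x)$ satisfies $h_x\chi(x+iy)=\chi\gamma(x+iy)$ for small $y$.

The map $\tilde h$ is realized. Inverses of realized maps are realized. If $\gamma_i$ is realized on $K_i$, then $\gamma_2\gamma_1$ is realized on $K_1\cap\gamma_1^{-1}K_2$, provided this set has positive measure. Translations by elements of $\Lambda$ are realized almost everywhere, by branches of $g^{\pm n}$, since $\chi$ takes each boundary value only on a null set.

Let $X_\gamma$ be the surface of germs containing the curve $\zeta\mapsto(\chi(\zeta),\chi\gamma(\zeta))$.

**Lemma 3.7.** *Let $\gamma$ be realized. Suppose there are $s_i\to0$ and positive integers $n_i,n_i'$ with $s_i\equiv n_i\alpha$ and $\lambda s_i\equiv n_i'\alpha\pmod1$. Then $X_\gamma$ is compact and $\lambda=1$. In particular, $X_\gamma$ is compact for every realized translation.*

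*Proof.* The map $(g^{n_i},g^{n_i'})$ induces a self-map $G_i$ of $X_\gamma$, which acts on the parameter by $\zeta\mapsto\zeta+s_i$. So $G_i\to\mathrm{id}$ on an open set.

Suppose $X_\gamma$ is not compact. By Lemma 2.1, either it is hyperbolic, or it is $\mathbb C$ or $\mathbb C^*$ and all the $G_i$ are automorphisms. In both cases $G_i\to\mathrm{id}$ on all of $X_\gamma$. But $X_\gamma$ contains the graph of $h_x$. So $g^{n_i}\to\mathrm{id}$ near the point $\chi(x)\in J$, contradicting Levin's theorem.

Thus $X_\gamma$ is compact, and $n_i=n_i'$ by Lemma 2.1. Then $(\lambda-1)s_i$ is an integer tending to zero. Since $s_i\neq0$, we get $\lambda=1$. ∎

For real $\beta$, let $\tau_\beta$ be the rotation of $A$ given by $\chi(\zeta)\mapsto\chi(\zeta+\beta)$. The numbers $\beta$ for which $\tau_\beta$ is an algebraic function form a group $\mathcal R$ containing $\Lambda$.

**Lemma 3.8.** *The group $\mathcal R/\Lambda$ is finite.*

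*Proof.* For $\beta\in\mathcal R$, let $Z_\beta$ be the irreducible curve containing the graph of $\tau_\beta$. It is invariant under $(g,g)$, which induces a rational map $G$ of degree $d$ on its normalization. By Lemma 2.1, $J_G=\pi_1^{-1}J=\pi_2^{-1}J$.

We use two facts about a rational map of degree $d$. It has at most $2d-2$ nonrepelling cycles and at most $2d-2$ invariant rotation domains [Sh]. It has cycles of every period at least five (Baker; see [Be, §6.2]).

Each rotation of $A$ whose graph lies in $Z_\beta$ gives a different component of $\pi_1^{-1}(A)$, and this component is an invariant rotation domain of $G$. So $Z_\beta$ contains the graphs of at most $2d-2$ rotations.

Put $\ell=(2d+3)!$. Then $G^\ell$ has a repelling fixed point. Its projections $p,p'$ are repelling fixed points of $g^\ell$, with multipliers $\kappa,\kappa'$. In linearizing coordinates at these three points, $\pi_1$ and $\pi_2$ are monomials. The corresponding germ of $Z_\beta$ is therefore
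$$t\mapsto(t^{e},\,c_\beta t^{e'}),$$
where $e,e'$ are coprime and $e'/e=\log|\kappa'|/\log|\kappa|$. There are finitely many possibilities for $(p,p')$, and we fix the linearizing coordinates at these points once and for all.

If $\beta_1,\beta_2$ give the same pair $(p,p')$, then multiplication by $c_{\beta_2}/c_{\beta_1}$ preserves the germ of $J$ at $p'$. The linear maps with this property form a subgroup of $\mathbb C^*$ containing $\kappa'$. They preserve the whole preimage of $J$ under the Poincaré function at $p'$, so the subgroup is discrete by Levin's theorem. Hence it contains $\kappa'^{\,\mathbb Z}$ with finite index. Moreover, if $c_{\beta_2}/c_{\beta_1}=\kappa'^{\,m}$ with $m\ge0$, then
$$Z_{\beta_2}=(\mathrm{id},g^{m\ell})Z_{\beta_1}=Z_{\beta_1+m\ell\alpha}.$$

Suppose $\mathcal R/\Lambda$ is infinite. Then we can find $2d-1$ elements of $\mathcal R$, distinct modulo $\Lambda$, with the same pair $(p,p')$ and the same class of $c_\beta$ modulo $\kappa'^{\,\mathbb Z}$. After adding multiples of $\alpha$, they give $2d-1$ distinct rotations on one curve. This is a contradiction. ∎

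*Proof of Theorem 3.1.* Let $\gamma=\tilde h$ have slope $\lambda$ and be realized on $K$. For small $s\in\Lambda$, the set $K\cap(K-s)$ has positive measure. Conjugating by $\gamma$ shows that translation by $\lambda s$ is realized. So $\lambda s\in\mathcal R$ by Lemma 3.7. Small elements generate $\Lambda$, so Lemma 3.8 gives $N\lambda\Lambda\subset\Lambda$ for some $N\geq1$.

Since $\Lambda$ is dense, some $s\in\Lambda$ makes $(\gamma K+s)\cap K$ a set of positive measure. So an affine map of slope $\lambda^2$ is realized. Let $p_i/q_i$ be the convergents of $\alpha$, and put $s_i=N^2(q_i\alpha-p_i)$ and $n_i=N^2q_i$. Then $\lambda^2s_i\equiv n_i'\alpha\pmod1$ for integers $n_i'$.

We claim that $n_i'>0$ for large $i$. This is clear if $\lambda$ is rational. Otherwise $\alpha$ is a real quadratic irrational and $\lambda\in\mathbb Q(\alpha)$. Write a bar for Galois conjugation. The coefficient of $\alpha$ in $s\in\Lambda$ is $(s-\bar s)/(\alpha-\bar\alpha)$. So $|\bar s_i|\to\infty$, and
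$$\frac{n_i'}{n_i}=\frac{\lambda^2s_i-\bar\lambda^2\bar s_i}{s_i-\bar s_i}\longrightarrow\bar\lambda^2>0.$$

Lemma 3.7 now gives $\lambda^2=1$. Thus $\gamma$ is a realized translation, and $X_\gamma$ is compact. The corresponding curve is $(g,g)$-invariant and contains the graph of $h$. ∎

## 4. Basins

In this section and the next we assume (i). Passing to iterates, we assume that all periodic Fatou components of $f$ and $g$ are invariant. A *basin* is an invariant attracting, superattracting or parabolic component.

Call a horseshoe *accessible* if some component $\Omega$ of $D\setminus J_f$ satisfies $\varphi_0(\Omega)\cup\varphi_1(\Omega)\subset\Omega$. We construct one using geometric coding trees, as in Przytycki–Zdunik [PZ], and Lyubich's count of inverse branches [Ly].

**Lemma 4.1.** *If $f$ has a basin $W$, then it has an accessible horseshoe.*

*Proof.* Let $b=\deg(f|_W)\ge2$, and use words in the letters $1,\dots,b$. Remove from $W$ the closure of the postcritical set, which is countable in $W$. In what remains, choose a point $z_*$ and paths $\gamma(i)$ from $z_*$ to its $b$ preimages $z(i)$ in $W$. Inductively, let $\gamma(i_1\dots i_n)$ be the lift of $\gamma(i_2\dots i_n)$ that starts at $z(i_1\dots i_{n-1})$, and call its endpoint $z(i_1\dots i_n)$. The points $z(vu)$ with $|v|=n$ are then the $b^n$ distinct preimages of $z(u)$ in $W$ under $f^n$.

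Cover the initial paths by finitely many discs on whose doubles all inverse branches are defined. Distinct branches of $f^{-n}$ on a disc have disjoint images. The area–diameter inequality for univalent maps therefore gives
$$\sum_{|w|=n}(\operatorname{diam}\gamma(w))^2\le C.$$
For a uniformly random infinite word $\omega$, the expected diameter of $\gamma(\omega|n)$ is thus $O(b^{-n/2})$. So the concatenated path converges almost surely to a point $z(\omega)\in J_f$, whose law $\nu$ is $f$-invariant.

The support of $\nu$ is infinite. Otherwise it would be a union of cycles in $J_f$, and $f$ would be injective on a neighbourhood of it. But for almost every $\omega$ and long prefixes $w$ of $\omega$, the distinct points $z(1w)$ and $z(2w)$ would lie in this neighbourhood and have the same image.

Choose $\ell$ with $(2\deg f-2)\sum_{n\ge\ell}b^{-n}\le1/2$. Choose $a\in\operatorname{supp}\nu$ and $r>0$ such that $B(a,4r)$ contains no critical value of $f^\ell$. Since there are countably many finite words, there is a word $u$ for which the following event has positive probability: $\omega$ begins with $u$, and its path from $z(u)$ onwards stays in $B(a,r)$.

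Call a finite word $w$ *confined* if it begins with $u$ and its path from $z(u)$ to $z(w)$ stays in $B(a,r)$. The proportion $\alpha_n$ of confined words of length $n\geq|u|$ decreases to a limit $\alpha_\infty>0$.

Call $v$ *good* if the branch of $f^{-|v|}$ sending $z(u)$ to $z(vu)$ extends univalently to $B(a,4r)$. Suffixes of good words are good, and all words of length $\ell$ are good. At each level, at most $2\deg f-2$ of the disjoint images contain a critical value of $f$. So the proportion $\beta_n$ of good words decreases to a limit $\beta_\infty\ge1/2$.

For $k\geq|u|$ and $n\ge2k+|u|$, the first $k$ letters of a word of length $n$ are independent of its last $k+|u|$ letters. So the proportion of words that are confined and have the form $vu$ with $v$ good is at least
$$\alpha_k\beta_kb^{-|u|}-(\alpha_k-\alpha_\infty)-(\beta_k-\beta_\infty).$$
This is positive for a large fixed $k$. The number of such $v$ therefore tends to infinity with $n$.

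By the area estimate, two of the corresponding branches map $D=B(a,2r)$ to sets of diameter less than $r/2$. These sets meet $B(a,r)$, so the two branches form a horseshoe. Each sends $z(u)$ to a point joined to $z(u)$ in $W\cap D$. So the horseshoe is accessible. ∎

From now on, $\sigma$ is injective on the disc $D$ of a horseshoe for $f$.

**Proposition 4.2.** *If $g$ has a basin $W$ that is not simply connected, then $\sigma$ is dynamical.*

*Proof.* Such a basin is infinitely connected. Choose an embedded figure eight $\Gamma\subset W$ that avoids the closure of the postcritical set and whose three complementary regions all meet $J_g$.

The plane graph $g^{-n}(\Gamma)$ has twice as many edges as vertices. By Euler's formula, it contains a simple closed curve with at most three edges. Both sides of this curve meet $J_g$, because every face of $g^{-n}(\Gamma)$ maps onto a face of $\Gamma$. By the shrinking lemma for inverse branches, the diameters of the edges tend uniformly to zero. So there are Jordan domains $\Delta_n$ that meet $J_g$, have boundary in the Fatou set, and shrink along a subsequence to a point $a\in J_g$.

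Choose $N$ and $z\in D$ with $g^N\sigma(z)=a$. Pull back a small $\Delta_n$ near $z$. This gives a domain $D'\Subset D$ that meets $J_f$, with $\partial D'\cap J_f=\emptyset$.

Take any $\omega$ as in Lemma 2.2 and a small $\delta$. Let $m_k$ be the least $m$ with $\operatorname{diam}g^m\psi_k(\overline{D'})\ge\delta$. For large $k$ this diameter is at most $\delta\operatorname{Lip}(g)$, so the maps $g^{m_k}\psi_k$ form a normal family on $D'$. They also form a normal family near $\partial D'$, where they omit $J_g$. A subsequence thus converges uniformly on $\overline{D'}$, and its limit is nonconstant. Apply Lemma 2.2(a). ∎

**Proposition 4.3.** *Suppose that the horseshoe is accessible and that $\sigma(\Omega)$ is eventually mapped into a simply connected basin $W$ of $g$. Then $\sigma$ is dynamical.*

*Proof.* Replace $\sigma$ by a suitable $g^m\sigma\varphi_w$. We may then assume that $\sigma$ is injective, that $\sigma(\Omega)\subset W$, and that $\infty\in J_g\setminus\overline{\sigma(D)}$.

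Fix $z_0\in\Omega$ and put $v_w=\sigma\varphi_w(z_0)$. By the Schwarz–Pick lemma, the hyperbolic distances $d_W(v_w,v_{wi})$ are bounded. Each set $g^m\psi_k(D)$ meets $J_g$. By Lemma 2.2(b), it therefore suffices to find $\omega$, not eventually periodic, such that

$(\ast)$ the orbit of $v_{\omega|k}$ visits a fixed compact subset of $W$ within $O(k)$ steps.

*Attracting case.* The map $g|_W$ is conjugate to a Blaschke product $T$ of degree at least two that fixes $0$. Since $|T'|>1$ on the unit circle, there is $\theta>1$ with $1-|T(\zeta)|\ge\theta(1-|\zeta|)$ near the circle. The point corresponding to $v_{\omega|k}$ has $1-|\zeta|\ge e^{-O(k)}$. So $(\ast)$ holds for every $\omega$.

*Parabolic case.* We choose a branch of the tree $(v_w)$ that avoids long stays near the parabolic point.

*Step 1: the boundary of the tree.* Let $w,w'$ have longest common prefix $u$. Assume that $|w|\ge|w'|$ and that $n=|w|-|u|$ is large. Put $r=|(\sigma\varphi_u)'(z_0)|$. Koebe's theorem gives $|v_w-v_{w'}|\ge cr$ and $\operatorname{dist}(v_w,J_g)\le Ce^{-cn}r$. Since $W\subset\mathbb C$ is simply connected,
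$$d_W(v_w,v_{w'})\ge\tfrac12\log\Big(1+\frac{|v_w-v_{w'}|}{\operatorname{dist}(v_w,J_g)}\Big)\ge c'n-C'.$$
So $w\mapsto v_w$ is a quasi-isometric embedding of the binary tree in $W\cong\mathbb H$.

By the Morse lemma, each branch $\omega$ stays within a uniform distance of a geodesic ray, with endpoint $x_\omega\in\partial\mathbb H$. If $\omega\neq\omega'$ have longest common prefix $u$, the visual distance between $x_\omega$ and $x_{\omega'}$ is comparable to $\exp(-d_W(v_\emptyset,v_u))$. Along a branch, this quantity tends to zero with bounded successive ratios. So the endpoints are distinct and form a uniformly perfect compact set $K$.

*Step 2: the model.* Put the Denjoy–Wolff point of $g|_W$ at $\infty\in\partial\mathbb H$. Then $g|_W$ becomes
$$T(\zeta)=\kappa\zeta+b-\sum_i\frac{c_i}{\zeta-a_i},\qquad\kappa\ge1,\quad c_i>0,\quad a_i,b\in\mathbb R,$$
with at least one pole $a_i$. In a parabolic basin, the hyperbolic distance between consecutive points of an orbit tends to zero, as one sees in the Fatou coordinate. This forces $\kappa=1$ and $b=0$. By fixing the first letter of $\omega$, we may assume $K\subset\mathbb R$.

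We have $T'>1$ on $\mathbb R$, and $|\operatorname{Im}T(\zeta)|\ge|\operatorname{Im}\zeta|$. So the postcritical set of $T$ avoids a strip $|\operatorname{Im}\zeta|<r_0$. All inverse branches of all iterates of $T$ are then univalent on the discs $B(x,r_0)$, $x\in\mathbb R$. We take $r_0$ smaller than the distances between the poles.

Call $\xi$ a *prepole of order $n$* if $T^n(\xi)$ is one of the $a_i$, and put $r_\xi=1/(T^n)'(\xi)\le1$. The pullback of $B(a_i,r_0)$ at $\xi$ contains $B(\xi,r_0r_\xi/4)$, and it contains no other prepole of order at most $n$. So distinct prepoles satisfy
$$|\xi-\xi'|\ge\tfrac{r_0}4\min(r_\xi,r_{\xi'}).\tag{4}$$

*Step 3: avoiding the prepoles.* We use the standard construction of badly approximable points [Sc]. By uniform perfectness, there are $\beta,\rho_0>0$ with the following property. Every closed interval of radius $\rho\le\rho_0$ centred on $K$ contains three closed intervals of radius $\beta\rho$, centred on $K$, whose doubles are disjoint.

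Put $\rho_k=\beta^k\rho_0$. Define the class of $\xi$ to be the least $k\geq0$ with $r_\xi>20\rho_k/r_0$. By (4), the double of an interval of radius $\rho_k$ contains at most one prepole of class $k$. So two of its three subintervals lie at distance at least $\beta\rho_k$ from every prepole of class $k$.

Repeating this choice gives $\epsilon>0$ and uncountably many $x\in K$ with $|x-\xi|\ge\epsilon r_\xi$ for all prepoles $\xi$. Choose such a point $x=x_\omega$ with $\omega$ not eventually periodic.

*Step 4: conclusion.* If $|T^n(x)-a_i|=\eta<r_0/2$, Koebe's theorem gives a prepole $\xi$ with $|x-\xi|\le C\eta r_\xi$. So the orbit of $x$ stays a definite distance from the poles. Since $|T(t)|\le|t|$ for large real $|t|$, the orbit is also bounded. Therefore $1<\theta\le T'\le\Theta$ along it, for some constants $\theta,\Theta$.

The point $v_{\omega|k}$ lies within bounded hyperbolic distance of a point $x+iy_k$, with $y_k\to0$ and $y_k\ge e^{-O(k)}$. Let $n$ be the largest integer with $(T^n)'(x)\,y_k\le r_0/8$. Then $n=O(k)$, the product $(T^n)'(x)\,y_k$ is comparable to one, and $T^n$ is univalent on $B(x,2y_k)$. By Koebe's theorem, $T^n(x+iy_k)$ lies in a fixed compact subset of $\mathbb H$. The Schwarz–Pick lemma now gives $(\ast)$. ∎

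## 5. Proof of Theorem A in case (i)

**Proposition 5.1.** *Let $\Omega$ be a component of $D\setminus J_f$. Suppose that each set $\sigma\varphi_i^j(\Omega)$, for $i\in\{0,1\}$ and $j\ge0$, is eventually mapped into a rotation domain of $g$. Then $\sigma$ is dynamical.*

*Proof.* Let $N$ be the total number of collars of $g$, and fix $i$. Choose $m$ such that the maps $\Phi_j=g^m\sigma\varphi_i^j$, $0\le j\le N$, send $\Omega$ into rotation domains.

Since $J_f$ is perfect, $\partial\Omega\cap D$ is not discrete. Choose a point of it where no $\Phi_j$ is critical, a small disc $D'$ around that point, and a component $\Omega'\subset\Omega$ of $D'\setminus J_f$. If $D'$ is small enough, each $\Phi_j$ is injective on $D'$ and sends $\Omega'$ into a collar. Two indices $j<j'$ give the same collar. By Theorem 3.1, the graph of $\Phi_{j'}\Phi_j^{-1}$ lies in a $(g,g)$-invariant irreducible curve $Z$.

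Put $r_i=j'-j$. The map $(g^m\sigma,\,g^m\sigma\varphi_i^{r_i})$ sends $\varphi_i^j(D')$ into $Z$, and hence sends all of $D$ into $Z$. By Lemma 2.1, the measure $\nu=\sigma^*\mu_g$ satisfies $(\varphi_i^{r_i})^*\nu=c_i\nu$ on $D$, with $c_i>0$. So Lemma 2.2(c) holds for the horseshoe $(\varphi_0^{r_0},\varphi_1^{r_1})$. ∎

We now finish case (i). Since the Julia sets are not smooth, both Fatou sets are nonempty.

If neither map has a basin, every Fatou component of $g$ is eventually mapped to a rotation domain. Proposition 5.1 then applies to any horseshoe.

Otherwise, replacing $\sigma$ by a local inverse if necessary, we may assume that $f$ has a basin. Take an accessible horseshoe from Lemma 4.1. The set $\sigma(\Omega)$ contains all the sets $\sigma\varphi_i^j(\Omega)$. It is eventually mapped into a multiply connected basin, a simply connected basin or a rotation domain. Propositions 4.2, 4.3 and 5.1 cover these three cases. ∎

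## 6. Proof of Theorem A in case (ii)

In case (ii), condition (c) of Lemma 2.2 holds for every horseshoe, because each $\varphi_i$ multiplies $\mu_f$ by a constant. It remains to prove the extension of Levin's theorem used in that lemma.

We use three results about a non-integrable rational map $f$.

- The numbers $\log|\lambda|$, where $\lambda$ runs over the nonzero multipliers of cycles, span an infinite-dimensional $\mathbb Q$-vector space (Ji–Xie–Zhang [JXZ]).
- If $J_f$ is not contained in a circle, repelling periodic points with non-real multiplier are dense in $J_f$ (Eremenko–van Strien [ES, Theorem 1 and the remark after Corollary 1]).
- The Hausdorff dimension of $\mu_f$ is less than that of $J_f$ (Zdunik [Zd]).

**Proposition 6.1.** *Let $f$ be non-integrable with smooth Julia set. Suppose holomorphic maps $h_j$ converge to the identity on a domain $V$ meeting $J_f$, and $C^{-1}\mu_f\le h_j^*\mu_f\le C\mu_f$ with $C$ fixed. Then $h_j=\mathrm{id}$ for large $j$.*

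*Proof.* Suppose, after passing to a subsequence, that no $h_j$ is the identity. The bound with constant $C$ is preserved under univalent limits and under conjugation by inverse branches of iterates of $f$.

*We may assume that the $h_j$ have no fixed points.* Take a horseshoe with $D\Subset V$, and a coded point $x$, with code $\omega$, that no $h_j$ fixes. Write $x=\varphi_{\omega|k}(x_k)$ and $a_k=\varphi_{\omega|k}'(x_k)$. Given a small $\epsilon>0$, choose $k=k(j)\to\infty$ with $|h_j(x)-x|$ comparable to $\epsilon|a_k|$.

Along a subsequence, $(\varphi_{\omega|k}-x)/a_k$ converges to a map $\psi$ in a fixed compact family of univalent maps. Since $h_j'\to1$, the conjugates $\varphi_{\omega|k}^{-1}h_j\varphi_{\omega|k}$ converge to $\psi^{-1}(\psi+c)$, with $|c|$ comparable to $\epsilon$. This holds on a fixed smaller disc containing the coded points. These limits have no fixed points and tend to the identity as $\epsilon\to0$. We replace the $h_j$ by them.

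*Rescaling produces translations.* Let $p$ be a repelling periodic point that is not postcritical, with multiplier $\lambda_p$ and Poincaré function $L_p:\mathbb C\to\mathbb P^1$. Put $\nu_p=L_p^*\mu_f$ and
$$\mathcal T_p=\{c\in\mathbb C:\ C^{-1}\nu_p\le\nu_p(\cdot+c)\le C\nu_p\}.$$
Multiplication by $\lambda_p$ scales $\nu_p$ by a constant. So the closed set $\mathcal T_p$ satisfies $\lambda_p\mathcal T_p=\mathcal T_p$.

Suppose that maps $k_j\to\mathrm{id}$ near $0$ satisfy the bound for $\nu_p$, and that $\lambda_p^{n_j}k_j(0)\to c$ with $n_j\to\infty$. Then
$$\lambda_p^{n_j}k_j(\lambda_p^{-n_j}z)\longrightarrow z+c\quad\text{on }\mathbb C,$$
so $c\in\mathcal T_p$. Applied to the $h_j$, this shows that some $\mathcal T_p$ contains a nonzero element.

Let $p'$ be another such periodic point. It is a regular value of $L_p$ and lies in its image. So there is an invertible germ $L_{p'}^{-1}L_p$ with value $0$; call its derivative $\kappa$. For $c\in\mathcal T_p$, conjugate the translation by $c\lambda_p^{-m}$ with this germ. We obtain maps $k_m\to\mathrm{id}$ with $k_m(0)\sim\kappa c\lambda_p^{-m}$. The group $\mathbb C^*/\lambda_{p'}^{\mathbb Z}$ is compact, so $\lambda_p^{-m}\lambda_{p'}^{n}\to1$ for some sequences $m,n\to\infty$. Hence $\kappa\mathcal T_p\subset\mathcal T_{p'}$.

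*The translations generate a flow.* By the results quoted above, we can choose three such points $p_1,p_2,p_3$ with $\log|\lambda_{p_1}|/\log|\lambda_{p_2}|$ irrational, and with $\lambda_{p_3}\notin\mathbb R$ if $J_f=\mathbb P^1$. Let $H\subset\mathbb C^*$ be the closed group generated by their multipliers. Passing from $p$ to $p_1$, $p_2$ and $p_3$ in turn, we find that $\mathcal T_{p_3}$ contains $cH$ for some $c\ne0$.

The group $H$ is not discrete, so it contains a nontrivial one-parameter subgroup. If this subgroup is $\mathbb R_{>0}$, the additive span of $H$ contains $\mathbb R$, and equals $\mathbb C$ when $\lambda_{p_3}\notin\mathbb R$. Otherwise the subgroup is a circle or a spiral, and the span is $\mathbb C$.

So the class of $\nu_{p_3}$ is invariant under a line of translations, and under all translations if $J_f=\mathbb P^1$. On an open piece of $J_f$, the measure $\mu_f$ is therefore equivalent to length if $J_f$ is a circle or an arc, and to area if $J_f=\mathbb P^1$. This contradicts Zdunik's theorem. ∎

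This completes the proof of Theorem A.

## 7. Proofs of the corollaries

*Corollary B.* Apply Theorem A to $\sigma=\mathrm{id}$ on $\mathbb P^1$. The two probability measures are proportional, so they are equal. The orbit of the diagonal under $(f^a,g^b)$ is a finite union of curves, none horizontal or vertical. So the orbit of $(z,z)$ has finitely many first coordinates exactly when it has finitely many second coordinates. ∎

*Corollary C.* Suppose $g^m(q)$ is periodic with repelling multiplier $\lambda$. In the linearizing coordinate there and a suitable coordinate at $q$, the map $g^m$ is $t\mapsto t^e$. Take $\varphi(t)=\lambda^{-1/e}t$.

Conversely, Theorem A gives $\varphi^*\mu_g=c\mu_g$ on a small disc $D$ about $q$ with $\varphi(D)\Subset D$. The proof of Lemma 2.2, up to equation (1), then applies to $\psi_k=\varphi^k$. It gives $g^{m'}\varphi^{k'}=g^m\varphi^k$ with $m'>m$ and $k'>k$. So $g^{m'-m}$ fixes $g^m(q)$, with multiplier $\varphi'(q)^{-e(k'-k)}$, where $e$ is the local degree of $g^m$ at $q$. This multiplier has modulus greater than one. ∎

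*Corollary D.* Suppose $\sigma$ exists. We may take $U$ to be a round disc. Put $\nu=\sigma^*\mu_f$, and choose a loxodromic $\gamma\in\Gamma$ with both fixed points in $U$. The intersection of the two round discs $U$ and $\gamma^{-1}U$ is connected and contains both fixed points. Theorem A, applied to $\sigma\gamma\sigma^{-1}$, gives $\gamma^*\nu=c\nu$ on this intersection. The measure $\nu$ has no atoms, and its support contains both fixed points. The attracting fixed point forces $c<1$, and the repelling one forces $c>1$. ∎
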